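\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\dv}{div}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}

\theoremstyle{plain}
\newtheorem{ithm}{Theorem}[section]
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
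\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title[Finiteness of Tate--Shafarevich groups]{Finiteness of Tate--Shafarevich groups via twisted Flach classes: the even symmetric powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Bloch--Kato Tate--Shafarevich group, summed over all primes, is finite for every critical twist of an even symmetric power of a newform without complex multiplication. The weight and the level are arbitrary, and the twist may involve an Artin representation. We carry out a variant of Flach's method on compact ball quotients, where there are no modular units. In their place we use the class of a covering of degree $p-1$, multiplied by powers of its Bockstein, and we compute its ramification by Oort--Tate theory.
\end{abstract}

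\maketitle
\tableofcontents

\section{Introduction}

\noindent Bloch and Kato \cite{BK} attach to a motive over $\Q$ a Selmer group and a Tate--Shafarevich group. They conjecture that the latter is finite, and that its order appears in a special value of the $L$-function. When this special value is non-zero, the Selmer group itself should be finite. This is an assertion about all primes at once: each primary part should be finite, and almost all of them should vanish. We prove it here for the critical values of the even symmetric powers of a modular form.

To formulate the problem, let $V=(V_\lambda)$ be a compatible system of representations of the Galois group of a number field $F$, indexed by the primes $\lambda$ of a coefficient field $L$, with stable lattices $V^\circ_\lambda$. Put
$$
\Sel(F,V)=\bigoplus_\lambda H^1_f(F,V_\lambda/V^\circ_\lambda).
$$
The summand consists of the classes whose restriction at each place $v$ lies in the image of $H^1_f(F_v,V_\lambda)$. The Tate--Shafarevich group $\Sha(F,V)$ is the quotient of $\Sel(F,V)$ by its maximal divisible subgroup, cf.\ \cite{Fl1}.

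Now let $f$ be a newform of weight $k\geq 2$ without complex multiplication, with Galois representations $V_{f,\lambda}$. For $r\geq 1$ put
$$
W_\lambda=\Sym^{2r}V_{f,\lambda}\otimes(\det V_{f,\lambda})^{-r}.
$$
Let $\nu$ be an Artin representation of $\Gal(\bar\Q/\Q)$, and let $c$ be complex conjugation. We give $W\otimes\nu(t)$ the lattices induced by stable lattices in the $V_{f,\lambda}$ and in $\nu$. This system is {\em critical} in the sense of Deligne exactly in the following two cases:
\begin{equation}\label{crit}
\begin{aligned}
&1\leq t\leq k-1 &&\text{and}\quad \nu(c)=(-1)^{r+t},\\
&2-k\leq t\leq 0 &&\text{and}\quad \nu(c)=(-1)^{r+t+1}.
\end{aligned}
\end{equation}
None of these points is central, so the Selmer group is expected to be finite at all of them.

The results in the literature known to us concern either $r=1$ or the two points $t=0,1$. For $r=1$, Flach \cite{Fl2} bounded the Selmer group of the symmetric square of an elliptic curve at almost all primes, using modular units on Hecke correspondences. Diamond, Flach and Guo \cite{DFG} determined its order in any weight, for $t=0,1$ and trivial $\nu$, outside a finite set of primes. Other critical twists of the symmetric square are treated by Loeffler and Zerbes \cite{LZ1,LZ2} at ordinary primes, under further hypotheses. For general $r$ and $t=0$ the Selmer group lies in the tangent space of a deformation ring. The finiteness of each primary part then follows from the work of Newton and Thorne \cite{NT}. See \cite{Th,AHTW} for extensions, and \cite{KP} for effective bounds for Hilbert modular forms. Our main result is the following.

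\begin{ithm}\label{main}
Let $f$ be a newform of weight $k\geq 2$ without complex multiplication, of any level and character, and let $r\geq1$. Let $\nu$ and $t$ satisfy \eqref{crit}. Then the group $\Sel(\Q,W\otimes\nu(t))$ is finite. Equivalently, $H^1_f(\Q,W_\lambda\otimes\nu(t))=0$ for every $\lambda$, and $\Sha(\Q,W\otimes\nu(t))$ is finite.
\end{ithm}

No prime is excluded. In particular, $\lambda$ may divide $2$ or the level, and $f$ may be non-ordinary or residually reducible at $\lambda$. We do not determine the order of the group.

The proof takes place on a compact unitary Shimura variety $X$ of dimension $(2r+1)(k-1)-1$ over a CM field $F$. The Hodge--Tate weights of $W$ are spaced $k-1$ apart. Therefore the Speh representation formed from $k-1$ copies of $W$ has trivial infinitesimal character, and it contributes to the cohomology of $X$ with constant coefficients. Let $\kappa$ be the canonical class of $X$, and let $i=2r(k-1)$. The following is contained in Theorem \ref{cohthm}.

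\begin{ithm}
A non-zero Hecke eigenspace in $H^i(X_{\bar\Q},L_\lambda)$ is a direct sum of copies of $W_\lambda(-i/2)$. Cup product with $\kappa^j$ is injective on it for $0\leq j\leq k-2$.
\end{ithm}

The length of this Lefschetz string is the length of the first range in \eqref{crit}. To exploit this, let $M$ be the lattice of homomorphisms from $H^i(X_{\bar\Q},\Z_\ell)$ to $H^{i+2j}(X_{\bar\Q},\Z_\ell(j))$, both taken modulo torsion. The Selmer group of $W(1+j)$ can be bounded by ramified cohomology classes with values in $M(-j)$.

We obtain such classes as follows. Let $p\equiv1 \bmod \ell^b$ be a prime which splits completely in $F$, and let $w\mid p$. The Hecke correspondence $Y\to X\times X$ at $w$ carries a group scheme of order $p$. Its generators form a covering with class $\chi\in H^1(Y,\Z/(p-1))$. Let $\beta\chi\in H^2(Y,\Z/\ell^b)$ be the Bockstein of $\chi$. We push the product $\chi\cup(\beta\chi)^j$ forward to $X\times X$. Globally, $\beta\chi$ has no Tate twist. Locally at $p$, however, it becomes the Chern class of the Oort--Tate line bundle, and on the graph of Frobenius this Chern class is proportional to $\kappa$. Propositions \ref{local} and \ref{residue} make precise the following statement.

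\begin{ithm}
For suitable $p$ this construction gives a class $\xi_w\in H^1(F,M(-j)/\ell^b)$, unramified outside $p$, $\ell$ and the bad primes of $X$. Its residue at $w$ is $\kappa^j\circ\Phi_w$, up to sign and up to non-zero integer factors independent of $p$, $\ell$ and $b$. Here $\Phi_w$ is the geometric Frobenius element.
\end{ithm}

The variety $X$ stays fixed as $\ell$ runs through almost all primes. All denominators in the argument come from its Betti cohomology or from the image of Galois, and this is the reason why almost all primary parts vanish.

For $j=0$ the construction is an analogue of Flach's, with Mazur's Shimura covering \cite{Ma} in place of the modular unit. Correspondences weighted by the cohomology of $\F_p^\times$ are the derived Hecke operators of Venkatesh \cite{Ve}, cf.\ also \cite{HV}; we let them act on the \'etale cohomology of $X$ over $F$. The device of changing a Tate twist by roots of unity goes back to Soul\'e \cite{So}. For Tate motives, a link between Galois extensions and Chern classes of Hodge bundles was found by Feng, Galatius and Venkatesh \cite{FGV}. The description of the covering at $p$ by Oort--Tate parameters is taken from Harris and Taylor \cite{HT2} and from Haines and Rapoport \cite{HR}. The method does not reach the odd symmetric powers, since these do not occur in the endomorphisms of an irreducible representation of $\SL_2$.

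The sections are arranged as follows. Conventions are collected in \S\ref{notation}. In \S\ref{moduli} we introduce $X$ and $Y$, and determine the divisor of the Oort--Tate parameter at each place above $p$. In \S\ref{coh} we find $W$ in the cohomology of $X$. In \S\ref{classes} we define the classes $\xi_w$ and establish their local properties. In \S\ref{finite} we apply global reciprocity and prove Theorem \ref{main}. The Appendix contains a lemma on semi-stable models which is used at the primes of bad reduction.

\section{Notation}\label{notation}

Number fields are subfields of $\bar\Q\subset\C$. We write $\Gamma_F$ for $\Gal(\bar\Q/F)$, and $\varepsilon$ for the $\ell$-adic cyclotomic character. If $F$ is a CM field, $F^+$ is its maximal totally real subfield. For a variety $Z$ over $F$ we put $\bar Z=Z_{\bar\Q}$.

We fix $f$, $r$ and an integer $j$ with $0\leq j\leq k-2$, and we set
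$$
n=2r+1,\qquad m=k-1,\qquad N=nm,\qquad d=N-1 .
$$
The coefficient field $L$ may be enlarged at will, since this affects none of our assertions. The letter $\lambda$ denotes a prime of $L$, with residue characteristic $\ell$ and complete local ring $\cO_\lambda$. By a {\em constant} we mean a family $C=(C_\lambda)$ of non-zero elements $C_\lambda\in\cO_\lambda$, almost all of which are units. We usually drop the index $\lambda$ from constants and representations.

Let $T\subset W$ be the lattice induced by a stable lattice in $V_{f,\lambda}$. We write $W(g)$ for the action of $g\in\Gamma_\Q$ on $W$, and we put
$$
A=(W/T)(1+j).
$$

The representation $W$ of $\PGL_2$ occurs once in $\End(W)$. It is generated there by the $r$-th power of a non-zero nilpotent element of $\mathfrak{sl}_2$. We fix an equivariant injection
$$
e:T\longrightarrow\End(T),
$$
induced for all $\lambda$ by a single map of $\Z$-lattices. Passing to the adjoint for the invariant form on $W$ multiplies $e(x)$ by $(-1)^r$ and inverts $W(g)$. Hence
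\begin{equation}\label{sym}
\tr\big(e(x)W(g)\big)=(-1)^r\tr\big(e(x)W(g)^{-1}\big).
\end{equation}

At every finite place $v$ of a number field $F$, the Weil--Deligne representation of $W$ is pure of weight $0$, by \cite{Ca} for $v\nmid\ell$ and \cite{Sa} for $v\mid\ell$. For $W(1+j)$, Frobenius therefore has negative weights on the kernel of monodromy. It follows that
\begin{equation}\label{ef}
H^1_f(F_v,W(1+j))=\begin{cases}0,& v\nmid\ell,\\ H^1_e(F_v,W(1+j)),& v\mid\ell.\end{cases}
\end{equation}
We recall that $H^1_e$ and $H^1_g$ annihilate each other under local Tate duality \cite[Prop.~3.8]{BK}.

\section{The moduli schemes}\label{moduli}

\subsection{Global data}\label{data}
We start from a CM field $F_0$, Galois over $\Q$, and a prime $\ell_0$. Given a CM field $F$, we call a rational prime {\em split} if all places of $F^+$ above it split in $F$. This is the case if it splits in an imaginary quadratic subfield of $F$.

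\begin{lemma}\label{field}
There is a CM field $F\supset F_0$, Galois over $\Q$ and with $[F^+:\Q]$ even, which has the following properties.

\smallskip
\noindent{\rm (i)} It contains an imaginary quadratic field $E$ in which $\ell_0$ splits. Every prime which ramifies in $F$ or divides the level of $f$ is split.

\smallskip
\noindent{\rm (ii)} The system $W|_{\Gamma_F}$ corresponds to a unitary cuspidal representation $\Pi_0$ of $\GL_n(\mathbb A_F)$. This representation is self-dual and $c$-invariant, has trivial central character, and has Iwahori-fixed vectors above $\ell_0$.
\end{lemma}

\begin{proof}
Choose a totally real Galois field $F_1\supset F_0^+$ of even degree, over which the inertia groups above $\ell_0$ act unipotently on $W_\lambda$ for $\lambda\nmid\ell_0$. By \cite[Thm.~5.4.1]{BLGGT} we may enlarge $F_1$ so that $W$ becomes automorphic over it. By Dirichlet's theorem there are primes $q_1,q_2,q_3\equiv3\bmod4$ such that the fields $E_i=\Q(\sqrt{-q_i})$ satisfy the following conditions. The prime $\ell_0$, the primes ramified in $F_0F_1$ and those dividing the level of $f$ split in $E_1$. Moreover $q_1$ splits in $E_2$, $q_2$ splits in $E_3$, and $q_3$ splits in $E_1$. Take $F=F_0F_1E_1E_2E_3$ and $E=E_1$. We obtain $\Pi_0$ by base change \cite{AC} along the abelian extension $F/F_1$. It is cuspidal because $W$ is irreducible on every open subgroup of $\Gamma_\Q$.
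\end{proof}

Let $\Pi$ be the representation in the discrete spectrum of $\GL_N(\mathbb A_F)$ with cuspidal support $\Pi_0|\cdot|^{(m-1)/2},\ldots,\Pi_0|\cdot|^{(1-m)/2}$, cf.\ \cite{MW}. At a place $x$ where $\Pi_{0}$ is induced from unitary characters $\psi_1,\ldots,\psi_n$, the component $\Pi_x$ is induced from the characters $\psi_a\circ\det$ of $\GL_m$. This applies to the unramified places. It also applies to the infinite places, where the characters are $(z/\bar z)^{am}$ with $|a|\leq r$. The numbers
$$
am+b,\qquad |a|\leq r,\quad b=\tfrac{m-1}2,\tfrac{m-3}2,\ldots,\tfrac{1-m}2,
$$
are $\frac{N-1}2,\frac{N-3}2,\ldots,\frac{1-N}2$. Thus $\Pi_\infty$ is one of the unitary representations with non-zero cohomology for the trivial coefficient system \cite{VZ}.

Choose a prime $q_0\neq\ell_0$ which splits completely in $F$ and does not divide the level of $f$, and a place $w_0\mid q_0$. Let $B$ be the central simple $F$-algebra of degree $N$ which has invariants $1/m$ and $-1/m$ at $w_0$ and $w_0^c$, and is split elsewhere. There is a PEL datum on a free $B$-module of rank one whose unitary group has the following local forms. It has signature $(1,N-1)$ at the given real place of $F^+$, it is definite at the other real places, and it is quasi-split at the finite places not below $w_0$. Indeed, by \cite[\S2]{Cl}, cf.\ \cite[Lemma I.7.1]{HT1}, there is no obstruction if $N$ is odd. If $N$ is even the obstruction is the class modulo $2$ of $[F^+:\Q]N/2-1+n$, which is zero. Let $G$ be the corresponding group of unitary similitudes over $\Q$.

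Fix a Hecke character of $E$ which extends the quadratic character of $E/\Q$ and ramifies only at split primes, cf.\ \cite[\S7]{Sh}. It serves to define the endoscopic transfer. Let $S$ be a finite set of split primes which contains $\ell_0$, $q_0$ and the primes where $F$, $f$ or this character ramify.

For $q\in S$, the group $G(\Q_q)$ is the product of $\Q_q^\times$ and of inner forms of $\GL_N(F_x)$, one for each pair $\{x,x^c\}$ above $q$. Let $\pi_q$ be its representation which is trivial on $\Q_q^\times$ and is $\Pi_x$ on the factor at $x$. At $w_0$ the factor is $\GL_n$ of a division algebra of degree $m$, and we take instead the representation induced from the characters $\psi_a\circ{\rm Nrd}$.

We choose a neat compact open subgroup $K=\prod K_q$ of $G(\mathbb A_f)$ as follows. It is hyperspecial outside $S$, and an Iwahori subgroup at $\ell_0$. For the other $q\in S$, it is so small that $\pi_q^{K_q}\neq0$ and that the multipliers of its elements are norms from $E\otimes\Q_q$. These two conditions also hold at $\ell_0$. Finally we put
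$$
\Sigma=\{\ell\mid \ell\notin S\}\cup\{\ell_0\}.
$$

\subsection{Definition of $X$}
Let $X$ be the moduli scheme over $F$ of polarized abelian varieties $\mathcal A$ with $B$-action and $K$-level structure attached to these data, cf.\ \cite[\S5]{Ko2}, \cite[III.1]{HT1}. It is smooth and projective of dimension $d$. The components of $X(\C)$ are quotients of the unit ball, so the canonical bundle is ample. We denote its Chern class by $\kappa$.

Let $v$ be a place of $F$ above a prime $\ell\in\Sigma$. The moduli problem gives a flat model $\cX$ over $\cO_{F_v}$. If $\ell\notin S$, it is smooth \cite{Ko2}. If $\ell=\ell_0$, it is strictly semi-stable \cite[\S3]{TY}. In the second case the Iwahori structure is a chain of $N$ isogenies between one-dimensional $\ell$-divisible groups, and the special fiber is the sum of the $N$ smooth divisors on which these isogenies have connected kernel. Hecke correspondences prime to $\ell$ preserve each of these divisors.

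In \cite{TY} the algebra $B$ is a division algebra, but for these statements this serves only to make $\cX$ projective. Here projectivity follows from the usual argument with N\'eron models. Indeed, the Lie algebra of the toric part of a degeneration would involve every embedding of $F$, whereas $\Lie\mathcal A$ does not, since there is a definite real place.

\subsection{Definition of $Y$}
We call a prime $p\notin S$ {\em auxiliary} if it splits completely in $F$ and the scalar $p$ lies in $K^p$. The second condition holds when $p\equiv1$ modulo a fixed integer $N_0$.

Let $p$ be auxiliary. By Morita equivalence,
$$
\mathcal A[p^\infty]=\prod_{x\mid p}\cG_x^{\,N},
$$
where $\cG_x$ has height $N$ and $\cG_{x^c}$ is dual to $\cG_x$. On the model $\cX$ at a place $v\mid p$, the signature condition says:
\begin{equation}\label{dims}
\dim\cG_v=1,\qquad \cG_x\text{ is \'etale if } x\neq v\text{ and }x|_E=v|_E .
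\end{equation}

Fix $w\mid p$. Let $Y$ be the moduli scheme of pairs $(\mathcal A,P)$, where $\mathcal A$ is a point of $X$ and $P\subset\cG_w[p]$ is a finite flat subgroup of order $p$. The same definition gives a projective model $\cY$ over each $\cX$. We define a subgroup $Q\subset\mathcal A[p]$ by its components. The $w$-part is $P^N$. The $x$-part is zero for the other $x$ with $x|_E=w|_E$. The remaining parts are the annihilators of these under the Weil pairing. Then $\mathcal A'=\mathcal A/Q$ is again a point of the moduli problem, and we obtain
$$
\pi=(\pi_1,\pi_2):\cY\longrightarrow\cX\times\cX,\qquad (\mathcal A,P)\longmapsto(\mathcal A,\mathcal A').
$$
At places $v\nmid p$, the group $P$ is \'etale and both $\pi_i$ are finite \'etale.

The isogeny $\mathcal A'\to\mathcal A$ with kernel $\mathcal A[p]/Q$ is of the same kind, with $w$ replaced by $w^c$ and $P$ replaced by its Cartier dual $P^\vee$. It respects the level structures because $p\in K^p$. Thus $\cY$ is also, by means of $\pi_2$, the moduli scheme of pairs $(\mathcal A',P^\vee)$ for the place $w^c$.

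\subsection{The structure of $\cY$ above $p$}
Let $v\mid p$, so that $\cO_{F_v}=\Z_p$. We indicate special fibers by an index $s$. By Oort and Tate \cite{OT}, cf.\ \cite[\S3.3]{HR}, the group $P$ is given by a line bundle $\cL$ on $\cY$ and sections
$$
\delta\in\Gamma(\cL^{p-1}),\qquad\delta'\in\Gamma(\cL^{1-p}),\qquad \delta\delta'\in p\Z_p^\times .
$$
Its points are the sections $z$ of $\cL$ with $z^p=\delta z$, and $\F_p^\times$ acts on them through the Teichm\"uller character. The group $P$ is \'etale exactly where $\delta$ is invertible. Where $\delta=0$, its Lie algebra is $\cL$. Cartier duality replaces $(\cL,\delta,\delta')$ by $(\cL^{-1},\delta',\delta)$.

We write $\omega$ for the canonical bundle of $\cX_s$, and $\Fr$ for its Frobenius endomorphism. The sign $\sim$ means equality up to torsion in the Picard group.

\begin{prop}\label{divisor}
The scheme $\cY$ is regular, with reduced special fiber.

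\smallskip
\noindent{\rm (i)} If $v=w$, then $\dv(\delta)=D$, where $\pi_1$ maps $D$ isomorphically onto $\cX_s$. On $D$ we have $\pi_2=\Fr\circ\pi_1$ and $\cL^N\sim\pi_1^*\omega^{-1}$.

\smallskip
\noindent{\rm (ii)} If $v=w^c$, then $\dv(\delta)=\cY_s-D'$, where $\pi_2$ maps $D'$ isomorphically onto $\cX_s$. On $D'$ we have $\pi_1=\Fr\circ\pi_2$ and $\cL^N\sim\pi_2^*\omega$.

\smallskip
\noindent{\rm (iii)} For the other $v\mid p$, the divisor of $\delta$ is $0$ or $\cY_s$.
\end{prop}

\begin{proof}
In case (iii), $\cG_w$ is \'etale or multiplicative by \eqref{dims}. Hence $\cY$ is \'etale over $\cX$, and one of $\delta,\delta'$ is invertible.

In case (i), $\cY$ has semi-stable reduction \cite{HT2}, cf.\ \cite{Go}. We identify $\dv(\delta)$ as in \cite[Lemma 3.4.2]{HR}. Since $\dv(\delta)+\dv(\delta')=\cY_s$, the divisor of $\delta$ is reduced. Its support is the locus where $P$ is connected. Over a field, the only connected subgroup of order $p$ in a one-dimensional $p$-divisible group is the kernel of Frobenius. So $\dv(\delta)$ is the image $D$ of the section of $\pi_1$ over $\cX_s$ defined by this kernel. On $D$, the group $Q$ is the kernel of the Frobenius isogeny of $\mathcal A$. Hence $\pi_2=\Fr\circ\pi_1$. Moreover $\cL|_D=\Lie\cG_w$.

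Let $0\to\mathcal F\to\mathcal D\to\Lie\cG_w\to0$ be the Hodge filtration of the covariant Dieudonn\'e bundle of $\cG_w$ on $\cX_s$. By Serre--Tate and Grothendieck--Messing theory, the tangent bundle of $\cX_s$ is $\Hom(\mathcal F,\Lie\cG_w)$. Therefore
$$
\omega^{-1}\cong(\Lie\cG_w)^N\otimes(\det\mathcal D)^{-1}.
$$
The graded pieces of the conjugate filtration on $\mathcal D$ are the Frobenius pull-backs of those of the Hodge filtration. So $\det\mathcal D\cong(\det\mathcal D)^p$, and $\det\mathcal D$ is torsion. This proves (i).

Assertion (ii) is assertion (i) for the pair $(\mathcal A',P^\vee)$, with $D'=\dv(\delta')$.
\end{proof}

\section{The cohomology of $X$}\label{coh}

\subsection{Formulation of the result}
Let $\mathbf G=\Res_{E/\Q}\mathbb G_m\times\Res_{F/\Q}\GL_N$, and let $\mathbb T^S$ be its spherical Hecke algebra outside $S$. Base change maps $\mathbb T^S$ to the spherical Hecke algebra of $G$, surjectively at the primes which split in $E$. In this way $\mathbb T^S$ acts semi-simply on $H^*(X(\C),\C)$.

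Let $U^i$ be the sum of the eigenspaces in degree $i$ whose character agrees with that of $1\otimes\Pi$ at almost all primes. There is a finite set $S'\supset S$ outside which all these characters agree with that of $1\otimes\Pi$. After enlarging $L$, the space $U^i$ and the Hecke projector onto it are defined over $L$. We obtain a $\Gamma_F$-stable direct summand $U^i_\lambda$ of $H^i(\bar X,L_\lambda)$.

\begin{thm}\label{cohthm}
There is an integer $\mu\geq1$ such that, for all $\lambda$ and $0\leq j\leq m-1$,
$$
U_\lambda^{2rm+2j}\cong W_\lambda(-rm-j)^{\oplus\mu}
$$
as representations of $\Gamma_F$. Cup product with $\kappa^j$ maps $U^{2rm}$ isomorphically onto $U^{2rm+2j}(j)$.
\end{thm}

\subsection{A result of Ribet}
Put $\Gamma'=\Gal(\bar\Q/F\Q^{\rm ab})$.

\begin{lemma}\label{image}
{\rm (i)} The group $W(\Gamma')$ is Zariski dense in $\PGL_2$. Its $\cO_\lambda$-span contains $C\End(T)$ for some constant $C$.

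\smallskip
\noindent{\rm (ii)} There are elements $\sigma_\lambda\in\Gamma_F$, acting trivially on $W_\lambda$, such that the numbers $\varepsilon(\sigma_\lambda)^{1+j}-1$ form a constant.
\end{lemma}

\begin{proof}
We use the theorem of Momose and Ribet \cite{Ri}. It gives a quaternion algebra $\mathcal B$ over a number field $L_0$, and an open subgroup of $\Gamma_\Q$ independent of $\ell$, with the following property. The image of this subgroup in the $\ell$-adic representation of $f$ is conjugate to an open subgroup of
$$
\{x\in(\mathcal B\otimes\Q_\ell)^\times\mid {\rm Nrd}(x)\in\Q_\ell^\times\}.
$$
For almost all $\ell$, this open subgroup lies between $\SL_2(\cO_{L_0}\otimes\Z_\ell)$ and $\GL_2(\cO_{L_0}\otimes\Z_\ell)$.

The group $\SL_2(\cO_{L_0}\otimes\Z_\ell)$ is generated by pro-$\ell$ groups, and it is perfect for $\ell\geq5$. Since $\Gamma'$ contains the commutators of $\Gamma_F$, its image contains this group for almost all $\ell$. For every $\ell$, its image contains an open subgroup of the elements of norm one. Now $\Sym^{2r}$ is an absolutely irreducible representation of $\SL_2(\F_\ell)$ for $\ell>2r$. So (i) follows from Burnside's theorem and Nakayama's lemma.

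It also follows that the index of $W(\Gamma')$ in $W(\Gamma_F)$ is finite and divides an integer $I$ independent of $\lambda$. For any $\sigma\in\Gamma_F$, the coset $\sigma^I\Gamma'$ thus contains an element which acts trivially on $W$. The character $\varepsilon$ takes the value $\varepsilon(\sigma)^I$ on it. This gives (ii), because $\varepsilon(\Gamma_F)$ has index at most $[F:\Q]$ in $\Z_\ell^\times$.
\end{proof}

\subsection{The trace of Frobenius}
Let $p\notin S'\cup\{\ell\}$ split completely in $F$, and let $w\mid p$. Let $\alpha_1,\ldots,\alpha_N$ be the Satake parameters of $\Pi_w$. We fix an isomorphism $\bar L_\lambda\cong\C$ over $L$.

\begin{prop}\label{trace}
There is a number $\mu\neq0$, independent of $\lambda$ and $w$, such that for all large $a$
$$
\sum_i(-1)^i\tr(\Phi_w^a\mid U^i_\lambda)=\mu\,p^{ad/2}(\alpha_1^a+\cdots+\alpha_N^a).
$$
\end{prop}

\begin{proof}
We combine three known identities. In \cite{Sh} and \cite{SS} they are applied to cuspidal representations, so we give the argument for $\Pi$.

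\smallskip
\noindent(a) {\em The stabilized point count} (\cite[\S7]{Ko1}, \cite[\S19]{Ko2}; see \cite{SS} for the unconditional statement). For $\varphi\in\mathbb T^{S\cup\{p\}}$ and large $a$,
$$
\sum_i(-1)^i\tr\big(\Phi_w^a\times\varphi\mid H^i(\bar X,\bar L_\lambda)\big)=\sum_H\iota_H\,ST^H_e(\varphi^H).
$$
Here $H$ runs over the elliptic endoscopic groups of $G$, which are the quasi-split groups $G(U(N_1)\times U(N_2))$ with $N_1+N_2=N$. The numbers $\iota_H$ are positive, and $ST_e^H$ is the elliptic part of the stable trace formula. Away from $p$ and $\infty$, the function $\varphi^H$ is a transfer of $1_{K_S}\otimes\varphi$. At $p$ it is spherical. At $\infty$ it is a fixed linear combination of stable pseudo-coefficients of discrete series. For the quasi-split inner form $H=G^*$, the component at $\infty$ is a non-zero multiple of the Euler--Poincar\'e function. The component at $p$ then has trace $p^{ad/2}\sum\alpha_i^a$ on the unramified representation with base change $1\otimes\Pi_p$. There is no ambiguity of normalization in this expression, because $\Pi$ is self-dual with trivial central character.

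\smallskip
\noindent(b) {\em Stable base change} (\cite[\S\S3--4]{La}, \cite[\S4]{Sh}). Let $\mathbf H=\Res_{E/\Q}H_E$, with its involution $\theta$. The function $\varphi^H$ is the base change transfer of a function on $\mathbf H(\mathbb A)$, whose archimedean component is a linear combination of twisted Lefschetz functions. Outside $S$ this is the fundamental lemma. In $S$ it holds because these primes are split and the multipliers of $K_S$ are norms. Since $F^+\neq\Q$, the term $ST_e^H(\varphi^H)$ is a fixed non-zero multiple of the twisted trace formula of $(\mathbf H,\theta)$, evaluated on that function.

\smallskip
\noindent(c) {\em The spectral expansion} (loc.\ cit.). This twisted trace formula is a linear combination of twisted traces of representations induced from the discrete spectrum of Levi subgroups of $\mathbf H$. Each $\theta$-stable representation in the discrete spectrum of $\mathbf H$ itself has a non-zero coefficient.

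\smallskip
As the level and the infinitesimal characters are fixed, only finitely many representations contribute. We may therefore choose $\varphi$ so that it acts by $1$ on $1\otimes\Pi$, and kills every term on either side which differs from $1\otimes\Pi$ at infinitely many primes. The left side of (a) becomes the left side of the proposition. A term with $H\neq G^*$, or one induced from a proper Levi subgroup, has the Hecke eigenvalues of an isobaric sum of at least two unitary discrete representations. By \cite{JS} and \cite{MW} it is killed by $\varphi$. So is every discrete representation of $\mathbf G$ other than $1\otimes\Pi$. What remains is a non-zero multiple of the twisted trace of the $\theta$-stable representation $1\otimes\Pi$.

This is a product of local terms, and the term at $p$ was given in (a). We have to see that the terms at $S$ and at $\infty$, which do not depend on $w$ or $a$, are non-zero. At $q\in S$, the term is a non-zero multiple of $\dim\pi_q^{K_q}$. For $q=q_0$ we use here the formula for an induced character. It shows that the characters of $\Pi_{w_0}$ and of the $w_0$-component of $\pi_{q_0}$ agree, up to a fixed sign, on matching regular classes.

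At $\infty$, the term is a non-zero multiple of the Lefschetz number of $\theta$ on the relative Lie algebra cohomology of $\Pi_\infty$. As $\Pi_\infty$ is unitary and cohomological, this cohomology is $\Hom_{K_\infty}(\bigwedge^*\mathfrak p,\Pi_\infty)$. Here $\mathfrak p$ is the non-compact part of the Cartan decomposition, modulo the split center of $G$. After an inner twist, $\theta$ acts by $-1$ on $\mathfrak p$, and its intertwining operator commutes with $K_\infty$. A single $K_\infty$-type of $\Pi_\infty$ occurs in $\bigwedge^*\mathfrak p$, and it has multiplicity one in $\Pi_\infty$ \cite{VZ}. The intertwining operator acts on it by a sign. Hence the Lefschetz number is, up to sign, the total dimension of the cohomology, which is not zero.
\end{proof}

\subsection{Proof of Theorem \ref{cohthm}}
The numbers $p^{d/2}\alpha_i$ are the eigenvalues of $\Phi_w$ on $\bigoplus_{j=0}^{m-1}W(-rm-j)$. Proposition \ref{trace} extends to all $a\geq1$, since both sides are sums of exponentials in $a$. The space $U^i_\lambda$ is pure of weight $i$, and $W$ is pure of weight $0$. By Chebotarev's theorem, $\mu$ is therefore a positive integer, and the semi-simplification of $U_\lambda^{2rm+2j}$ is $W(-rm-j)^{\oplus\mu}$.

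Hecke correspondences are \'etale, so they commute with $\kappa$. We have $2rm=d-(m-1)$. By the hard Lefschetz theorem, $\kappa^{j}$ is injective on $U^{2rm}$ for $j\leq m-1$. By dimensions, its image is $U^{2rm+2j}(j)$.

For the semi-simplicity we follow Fayad and Nekov\'a\v r \cite{FN}. Let $J$ be the Zariski closure of the image of $\Gamma_F$ on $U_\lambda^{2rm+2j}(rm+j)$. By Lemma \ref{image}, it is an extension of $\PGL_2$ by a unipotent group $J_u$. In particular it is connected. For $w$ as above, $G$ is split at $p$. By the congruence relation \cite{We}, $\Phi_w$ is then annihilated on $U_\lambda^*$ by the Hecke polynomial, whose roots are proportional to the $\alpha_i$. These are distinct as soon as $W(\Phi_w)$ has distinct eigenvalues, which is a non-empty open condition in $J$. So the semi-simple elements are dense in $J$. This means that a maximal torus of $J$ is its own centralizer, and hence has no zero weight in $\Lie J_u$. But a Levi subgroup $\PGL_2$ acts on $\Lie J_u$, and every non-zero representation of $\PGL_2$ has a zero weight. Thus $J_u=1$. \qed

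\subsection{Integral structures}
Let $\Lambda^i$ be the quotient of $H^i(\bar X,\Z_\ell)$ by its torsion, and put
$$
M=\Hom\big(\Lambda^{2rm},\Lambda^{2rm+2j}(j)\big).
$$
For $g\in\Gamma_F$, the action of $g$ followed by cup product with $\kappa^j$ is an element $\kappa^jg$ of $M$.

\begin{lemma}\label{pairing}
There are a constant $C$ and $\Gamma_F$-invariant pairings $\langle\ ,\ \rangle:T\times M\to\cO_\lambda$, $\cO_\lambda$-linear in the first variable, such that
$$
\langle x,\kappa^jg\rangle=C\,\varepsilon(g)^{-rm}\tr\big(e(x)W(g)\big),\qquad x\in T,\ g\in\Gamma_F .
$$
They vanish on $T\times M^{\Gamma_F}$.
\end{lemma}

\begin{proof}
Compose the Hecke projector onto $U^{2rm+2j}$ with the inverse of $\kappa^j$. This is a map of Betti cohomology groups with coefficients in $L$. After multiplication by a single integer $C_1\neq0$, it gives for every $\lambda$ an equivariant map
$$
\rho:\Lambda^{2rm+2j}(j)\otimes\cO_\lambda\longrightarrow U^\circ:=U_\lambda^{2rm}\cap(\Lambda^{2rm}\otimes\cO_\lambda)
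$$
with $\rho\kappa^j=C_1$ on $U^\circ$. By Theorem \ref{cohthm} there are equivariant maps $u:T(-rm)\to U^\circ$ and $u':U^\circ\to T(-rm)$ such that $u'u$ is a non-zero scalar $C_2$. For almost all $\lambda$, the group algebra acts on $U^\circ(rm)$ through the matrix algebra $\End(T)$, by Lemma \ref{image}. Then $U^\circ(rm)\cong T^{\oplus\mu}$, and we can take $C_2=1$. We put
$$
\langle x,z\rangle=\tr\big(e(x)\,u'\rho\,z\,u\big),\qquad C=C_1C_2 .
$$
The last assertion holds because $W$ has no invariant linear form.
\end{proof}

\section{The twisted Flach classes}\label{classes}

In this section $\ell\in\Sigma$. We put $Z=X\times X$ and $q=2d+2j+1$.

\subsection{Definition of $\xi_w$}
There is an integer $h\geq1$ which kills the torsion of $H^*(Z(\C),\Z)$, and also kills $H^q(\bar Z,\Z/\ell^b(d))^{\Gamma_F}$ for all $\ell$ and $b$. Indeed, let $h_0$ kill the torsion. Let $v$ be a place of good reduction, with norm $q_v$, and let $P_v$ be the characteristic polynomial of $\Phi_v$ on $H^q(\bar Z,\Q_\ell)$. For $v\nmid\ell$ it has integer coefficients and is independent of $\ell$. Also $P_v(q_v^d)\neq0$, since $q\neq2d$. The invariants are killed by $h_0^2P_v(q_v^d)$, and it suffices to use two places of different residue characteristics.

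Letting a class $z$ act by $y\mapsto{\rm pr}_{1*}(z\cup{\rm pr}_2^*y)$, we get a map
$$
H^{q-1}(\bar Z,\Z_\ell(d+j))\longrightarrow M .
$$
Multiplication by $h$ sends $H^{q-1}(\bar Z,\Z/\ell^b(d))$ into its submodule $H^{q-1}(\bar Z,\Z_\ell(d))/\ell^b$, and this submodule maps to $M(-j)/\ell^b$. Composing with the Hochschild--Serre edge map, we obtain for $F'=F$ or $F'=F_v$ a homomorphism
$$
\varrho_b:\ker\big(H^q(Z_{F'},\Z/\ell^b(d))\to H^q(\bar Z,\Z/\ell^b(d))\big)\longrightarrow H^1(F',M(-j)/\ell^b).
$$
These maps are compatible with localization and with change of $b$.

Now let $b\geq1$, let $p\equiv1\bmod\ell^b$ be an auxiliary prime, and let $w\mid p$. Fix a generator $\gamma$ of $\F_p^\times$. The generators of $P$ form an $\F_p^\times$-torsor over $Y$, and so define a class $\chi\in H^1(Y,\Z/(p-1))$. Let $\beta$ be the connecting map of the sequence of constant sheaves
\begin{equation}\label{bock}
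0\longrightarrow\Z/\ell^b\longrightarrow\Z/(p-1)\ell^b\longrightarrow\Z/(p-1)\longrightarrow0 .
\end{equation}
We define
$$
\Theta=\chi\cup(\beta\chi)^j\in H^{2j+1}(Y,\Z/\ell^b),\qquad
\xi_w=\varrho_b(h\,\pi_*\Theta)\in H^1(F,M(-j)/\ell^b).
$$
Here $\pi_*$ is the Gysin map of $\pi:Y\to Z$. It raises degrees by $2d$ and twists by $d$. Note that $\Theta$ extends to each model $\cY$ at a place $v\nmid p$, because the torsor does.

\subsection{The places not above $p$}
We first recall the complexes $\mathfrak T_b(d)$ of Sato \cite{Sat}. Let $v\mid\ell$, and let $\cZ$ be a projective semi-stable scheme over $\cO_{F_v}$ with generic fiber $Z_{F_v}$. The $\mathfrak T_b(d)$ form an inverse system of complexes of \'etale sheaves on $\cZ$. They are concentrated in degrees $\leq d$ and extend $\Z/\ell^b(d)$ from the generic fiber. Their cohomology groups are finite \cite[\S10.1]{Sat}. If $\cY\to\cZ$ is a proper map from a semi-stable scheme with $\dim\cZ-\dim\cY=d$, then the Gysin map of the generic fibers extends to
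\begin{equation}\label{gysin}
H^{2j+1}(\cY,\Z/\ell^b)\longrightarrow H^q(\cZ,\mathfrak T_b(d)),
\end{equation}
by \cite[Thm.~1.1.2]{Sat}.

\begin{lemma}\label{Hg}
Let $z\in\varprojlim_bH^q(\cZ,\mathfrak T_b(d))$ have image zero in $H^q(\bar Z,\Z_\ell(d))$. Then its class in $H^1(F_v,H^{q-1}(\bar Z,\Q_\ell(d)))$ lies in $H^1_g$.
\end{lemma}

\begin{proof}
Let $\Psi_b$ be the restriction to the special fiber of the derived direct image of $\Z/\ell^b(d)$ from the generic fiber. The restriction of $\mathfrak T_b(d)$ maps to $\tau_{\leq d}\Psi_b$. Consider the period map from the log-syntomic complex $\mathcal S_b(d)$ to $\Psi_b$. By \cite[Thm.~1.1]{CN}, its kernel and cokernel on the cohomology sheaves of degree $\leq d$ are killed by a power of $\ell$ independent of $b$. So the image of $z$ in $H^q(Z_{F_v},\Q_\ell(d))$ comes from rational log-syntomic cohomology. By \cite[Thm.~A]{NN}, this cohomology is the abutment of a spectral sequence with $E_2$-terms $H^*_{\rm st}(F_v,H^*(\bar Z,\Q_\ell(d)))$, which maps to the Hochschild--Serre spectral sequence. (See \cite{Ni} for the comparison of period maps.) Since $H^0_{\rm st}=H^0$ and $H^1_{\rm st}=H^1_g$, the lemma follows.
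\end{proof}

\begin{prop}\label{local}
{\rm (i)} The class $\xi_w$ is unramified at the places not above $S\cup\{\ell,p\}$.

\smallskip
\noindent{\rm (ii)} For every $a\geq1$ there is $b\geq a$ such that the following holds for all auxiliary $p\equiv1\bmod\ell^b$ and all $w\mid p$. At each place $v$ above $S\cup\{\ell\}$, the reduction of $\xi_w$ modulo $\ell^a$ lifts to $H^1(F_v,M(-j))$. For $v\mid\ell$, the lift can be chosen with image in $H^1_g(F_v,M(-j)\otimes\Q_\ell)$.
\end{prop}

\begin{proof}
At a place as in (i), the class $h\pi_*\Theta$ extends to the smooth proper scheme $\cX\times\cX$. It vanishes on $\bar Z$, hence over the strict henselization of $\cO_{F_v}$. This proves (i).

For (ii), let $v$ lie above $S\cup\{\ell\}$. If $v\nmid\ell$, let $B_b$ be the source of $\varrho_b$ over $F_v$. If $v\mid\ell$, Lemma \ref{product} gives a projective semi-stable model $\cZ$ of $Z$, independent of $p$, such that $\pi$ extends to a map $\cY\to\cZ$. In this case let $B_b$ be the kernel of
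$$
H^q(\cZ,\mathfrak T_b(d))\longrightarrow H^q(\bar Z,\Z/\ell^b(d)).
$$
In both cases the localization of $h\pi_*\Theta$ comes from $B_b$; in the second case we use \eqref{gysin}. The $B_b$ form an inverse system of finite groups which does not depend on $p$. For large $b$, the image of $B_b$ in $B_a$ is therefore the image of the inverse limit. An element of the inverse limit gives, through the maps $\varrho_b$, a class in $H^1(F_v,M(-j))$. For $v\mid\ell$ this class lies in $H^1_g$, by Lemma \ref{Hg}.
\end{proof}

\subsection{The residues above $p$}
For each $v\mid p$ choose an embedding $\bar\Q\to\bar\Q_p$ which induces $v$. We take the embedding for $w^c$ to be that for $w$ composed with $c$. Thus we may assume $\Phi_{w^c}=c\,\Phi_wc$. Restriction to tame inertia gives the residue map
$$
\partial_v:H^1(F_v,M(-j)/\ell^b)\longrightarrow M(-j-1)/\ell^b .
$$
Let $\zeta_v\in\bar\Q$ be the primitive $\ell^b$-th root of unity which maps to the Teichm\"uller lift of $\gamma^{(p-1)/\ell^b}$. Then
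\begin{equation}\label{zeta}
\zeta_{w^c}=\zeta_w^{-1}.
\end{equation}
We use $\zeta_w$ to identify $M(-j-1)/\ell^b$ with $M/\ell^b$, at all $v\mid p$.

\begin{prop}\label{residue}
Modulo the image of $M^{\Gamma_F}$ in $M/\ell^b$, we have
$$
N^j\,\partial_v(\xi_w)=\begin{cases}\pm h^2\,\kappa^j\Phi_w,& v=w,\\ \pm h^2\,\kappa^j\Phi_{w^c}^{-1},& v=w^c,\\ 0,&\text{for the other } v\mid p,\end{cases}
$$
with the same sign in the first two cases.
\end{prop}

\begin{proof}
We work over the strict henselization of $\cO_{F_v}=\Z_p$. It contains an $\ell^b$-th root of the Teichm\"uller lift of $\gamma$. This root identifies \eqref{bock} with the Kummer sequence
$$
1\longrightarrow\mu_{\ell^b}\longrightarrow\mu_{(p-1)\ell^b}\longrightarrow\mu_{p-1}\longrightarrow1,
$$
and on the first terms the identification is given by $\zeta_v$. The class $\chi$ becomes the class $[\delta]$ of the $\mu_{p-1}$-torsor $z^{p-1}=\delta$ in $\cL$. Its Bockstein becomes $\pm c_1(\cL)$. Hence
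$$
\Theta\otimes\zeta_v^{\otimes(j+1)}=\pm[\delta]\cup c_1(\cL)^j .
$$
Here and below, the unspecified signs depend only on conventions, and not on $v$.

The class $c_1(\cL)$ extends to the regular scheme $\cY$. The boundary of $[\delta]$ in the localization sequence for $\cY_s\subset\cY$ is, up to sign, the class of $\dv(\delta)$. Boundary maps commute with Gysin maps. On the smooth proper scheme $\cX\times\cX$, the boundary of a geometrically trivial class is, up to sign, the residue of its Hochschild--Serre class. Indeed, such a class is the cup product of the Kummer class of $p$ with a class which extends to $\cX\times\cX$. We conclude that
\begin{equation}\label{cycle}
\partial_v(\xi_w)\otimes\zeta_v^{\otimes(j+1)}=\pm h^2z_v,
\end{equation}
where $z_v\in M$ is the action of the cycle $\pi_*\big(c_1(\cL)^j\cap\dv(\delta)\big)$ on the cohomology of $\cX_s$.

We evaluate $z_v$ by Proposition \ref{divisor}. The cycle $\pi_*(c_1(\cL)^j\cap\cY_s)$ is the specialization of the corresponding cycle on the generic fiber, where $\cL^{p-1}$ is trivial. So it gives $0\in M$ if $j\geq1$. If $j=0$ it gives the class of $Y$, which lies in $M^{\Gamma_F}$. This settles the places $v\neq w,w^c$, and allows us to drop the term $\cY_s$ at $w^c$.

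The endomorphism $\Fr^*$ acts as $\Phi_v$, and we have $\Fr_*\Fr^*=p^d$ and $\Fr^*\kappa=p\kappa$. Torsion line bundles contribute nothing to $M$. Therefore
$$
N^jz_w=(-\kappa)^j\Fr^*=(-1)^j\kappa^j\Phi_w,\qquad
N^jz_{w^c}\equiv-\Fr_*\kappa^j=-p^{d-j}\kappa^j\Phi_{w^c}^{-1}.
$$
Now $p\equiv1\bmod\ell^b$. By \eqref{zeta}, passing from $\zeta_{w^c}$ to $\zeta_w$ in \eqref{cycle} multiplies the second expression by $(-1)^{j+1}$. Both terms then carry the sign $(-1)^j$.
\end{proof}

\section{Finiteness of the Selmer group}\label{finite}

\subsection{The reciprocity law}
We fix a basis of $\Z_\ell(1)$, and use it to identify $A$ with $W/T$ as a $\Gamma'$-module. Complex conjugation then acts on $A$ by $(-1)^{1+j}W(c)$. For $x\in A$, the traces below lie in $L_\lambda/\cO_\lambda$.

\begin{prop}\label{recip}
There is a constant $C$ with the following property. Let $\ell\in\Sigma$, and let $s$ be a cocycle which represents an element of $H^1_f(F,A)$. Then for all $g\in\Gamma'$,
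$$
C\Big(\tr\big(e(s(g))\,W(g)^{-1}\big)+\tr\big(e(s(cgc))\,W(cgc)\big)\Big)=0 .
$$
\end{prop}

\begin{proof}
The cocycle $s$ has values in $A[\ell^a]\cong T(1+j)/\ell^a$ for some $a$. Let $s_a$ be its class with these coefficients. Choose $b$ as in Proposition \ref{local}~(ii). Let $F'\supset F(\mu_{\ell^bN_0})$ be a finite Galois extension of $\Q$ through whose Galois group both $s$ and the action on $T/\ell^a$ factor. By Chebotarev's theorem there is a prime $p\notin S\cup\{\ell\}$, unramified in $F'$, with a place above it whose arithmetic Frobenius is the image of $g$. Since $g\in\Gamma'$, the prime $p$ is auxiliary and $p\equiv1\bmod\ell^b$. Let $w$ be the induced place of $F$. In $\Gal(F'/\Q)$ we have $\Phi_w=g^{-1}$ and $\Phi_{w^c}^{-1}=cgc$.

The pairing of Lemma \ref{pairing} gives a cup product $s_a\cup\xi_w\in H^2(F,\cO_\lambda/\ell^a(1))$. The sum of its local invariants is zero.

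Suppose that $v$ is not above $S\cup\{\ell,p\}$. By \eqref{ef}, $s$ is at $v$ the coboundary of an element of the unramified module $A$. So both classes are unramified, and the invariant vanishes.

Suppose that $v$ lies above $S\cup\{\ell\}$. The invariant can be computed by pairing the class of $s$ in $H^1(F_v,A)$ with the lift of $\xi_w$ given by Proposition \ref{local}~(ii). If $v\nmid\ell$, the first class is zero by \eqref{ef}. If $v\mid\ell$, it comes from $H^1_e(F_v,W(1+j))$, while the lift lies in $H^1_g$. In either case the invariant vanishes.

At $v\mid p$ the class $s_a$ is unramified. The invariant is $\langle s(\Phi_v^{-1}),\partial_v\xi_w\rangle$, up to a universal sign. We multiply the sum of these terms by $N^j$, and insert Proposition \ref{residue} and Lemma \ref{pairing}. Since $\varepsilon(\Phi_v)\equiv1\bmod\ell^a$, we obtain the asserted identity, where $C$ is $h^2$ times the constant of that lemma.
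\end{proof}

\subsection{The Selmer group over a CM field}
Put $\eta=(-1)^{r+j+1}$. A superscript $\eta$ indicates the subgroup on which $c$ acts by $\eta$.

\begin{thm}\label{CM}
For every CM field $F_0$ which is Galois over $\Q$, the group $\Sel(F_0,W(1+j))^\eta$ is finite.
\end{thm}

\begin{proof}
Choose a prime $\ell_0$, and let $F$ and $\Sigma$ be as in \S\ref{data}. We first show that the groups $H^1_f(F,A)^\eta$, for $\ell\in\Sigma$, are killed by a constant.

Let $s$ represent an element of this group, and let $g\in\Gamma'$. Then
$$
s(cgc)\equiv\eta\,(-1)^{1+j}\,W(c)s(g)\mod (cgc-1)A .
$$
The linear form $x\mapsto\tr(e(x)W(cgc))$ vanishes on $(cgc-1)A$. Using \eqref{sym}, we find
$$
\tr\big(e(s(cgc))W(cgc)\big)=(-1)^r\tr\big(e(s(g))W(g)\big)=\tr\big(e(s(g))W(g)^{-1}\big).
$$
So Proposition \ref{recip} becomes
\begin{equation}\label{vanish}
2C\tr\big(e(s(g))W(g)^{-1}\big)=0,\qquad g\in\Gamma'.
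\end{equation}

Let $\Gamma''$ be the kernel of $W$ on $\Gamma'$. For $\tau\in\Gamma''$ we have $s(\tau g)=s(\tau)+s(g)$. Subtracting \eqref{vanish} for $g$ from \eqref{vanish} for $\tau g$, we get
$$
2C\tr\big(e(s(\tau))W(g)^{-1}\big)=0,\qquad g\in\Gamma'.
$$
By Lemma \ref{image}~(i), $e(s(\tau))$ is killed by a constant. The kernel of $e$ on $W/T$ is killed by a fixed integer. Hence there is a constant $C'$ such that $C's$ vanishes on $\Gamma''$, and so comes from $H^1(\Gamma_F/\Gamma'',A)$.

The group $\Gamma_F/\Gamma''$ embeds into $W(\Gamma_F)\times\Gal(\Q^{\rm ab}/\Q)$. The element $\sigma_\lambda$ of Lemma \ref{image}~(ii) is therefore central in it, and acts trivially on its cohomology. It acts on $A$ by the scalar $\varepsilon(\sigma_\lambda)^{1+j}$. Thus $H^1(\Gamma_F/\Gamma'',A)$ is killed by the constant $\varepsilon(\sigma_\lambda)^{1+j}-1$. This proves our claim.

Each $H^1_f(F,A)$ is cofinitely generated over $\cO_\lambda$. So $H^1_f(F,A)^\eta$ is finite for all $\ell\in\Sigma$, and is zero for almost all $\lambda$. By Lemma \ref{image}~(i), $A^{\Gamma_F}$ is also finite, and zero for almost all $\lambda$. By inflation and restriction, the same two statements hold for $H^1_f(F_0,A)^\eta$. The set $\Sigma$ contains almost all primes, and it contains $\ell_0$. As $\ell_0$ was arbitrary, the theorem follows.
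\end{proof}

\subsection{Proof of Theorem \ref{main}}
Suppose first that $1\leq t\leq k-1$. Put $j=t-1$ and $V=W\otimes\nu(t)$. Then $\nu(c)$ is the scalar $\eta$. The field cut out by $\nu$ is therefore totally real or CM, and it lies in a CM field $F_0$ which is Galois over $\Q$. Restriction maps $\Sel(\Q,V)$ to a sum of $\dim\nu$ copies of $\Sel(F_0,W(t))^\eta$. The kernel is finite, because $\bigoplus_\lambda A^{\Gamma_{F_0}}$ is finite. By Theorem \ref{CM}, the group $\Sel(\Q,V)$ is finite.

The systems in the second line of \eqref{crit} are the Tate duals $V^*(1)$ of those in the first. Their lattices agree with the dual lattices, up to isomorphism, for almost all $\lambda$. Neither $V_\lambda$ nor $V_\lambda^*(1)$ has invariants. So Poitou--Tate duality gives, by \cite[II.2.2.2]{FPR},
\begin{equation}\label{PT}
\dim H^1_f(\Q,V_\lambda)-\dim H^1_f(\Q,V_\lambda^*(1))=\dim D_{\rm dR}(V_\lambda)/{\rm Fil}^0-\dim V_\lambda^{c=1}.
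\end{equation}
Both dimensions on the right are $(r+1)\dim\nu$. Hence $H^1_f(\Q,V_\lambda^*(1))=0$ for all $\lambda$, and $\Sel(\Q,V^*(1))=\Sha(\Q,V^*(1))$. By the generalized Cassels--Tate pairing \cite{Fl1}, this group is dual, prime by prime, to the finite group $\Sha(\Q,V)$. \qed

\begin{remark}
Formula \eqref{PT} gives a check on the signs in Proposition \ref{residue}. For a character $\nu$ with $\nu(c)=-\eta$, its right side equals $1$. So the part of $\Sel(F,W(1+j))$ on which $c$ acts by $-\eta$ is infinite. On this part the two terms of Proposition \ref{recip} cancel, as they must.
\end{remark}

\section{Appendix: Self-products of semi-stable schemes}

\subsection{A resolution which receives Hecke correspondences}
Let $R$ be a discrete valuation ring with uniformizer $\varpi$. Let $\cX$ be a strictly semi-stable $R$-scheme, whose special fiber is a sum $\cX_1+\cdots+\cX_t$ of smooth divisors. Let $I_a$ be the ideal of $\cX_1+\cdots+\cX_a$. We denote by $\cZ$ the blow-up of $\cX\times_R\cX$ in the ideal
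$$
\prod_{a,b}\big({\rm pr}_1^*I_a+{\rm pr}_2^*I_b\big).
$$
It has the same generic fiber as $\cX\times_R\cX$, and it equals $\cX\times_R\cX$ when $t=1$. Resolutions of this kind go back to Gross and Schoen \cite{GS}.

\begin{lemma}\label{product}
{\rm (i)} The scheme $\cZ$ is strictly semi-stable.

\smallskip
\noindent{\rm (ii)} Let $\pi_1,\pi_2:\cY\to\cX$ be \'etale maps with $\pi_1^*\cX_a=\pi_2^*\cX_a$ for all $a$. Then $(\pi_1,\pi_2)$ lifts to $\cZ$.
\end{lemma}

\begin{proof}
Locally, $\cX\times_R\cX$ is smooth over the spectrum of
$$
R[x_1,\ldots,x_u,y_1,\ldots,y_{u'}]/(x_1\cdots x_u-\varpi,\ y_1\cdots y_{u'}-\varpi).
$$
Up to repetitions and unit ideals, the factors which we blow up are the ideals $(x_1\cdots x_a,\ y_1\cdots y_b)$. At each point of $\cZ$, the partial products $x_1\cdots x_a$ and $y_1\cdots y_b$ are therefore totally ordered by divisibility. So $\cZ$ is covered by charts indexed by the ways of merging these two chains into a single chain from $1$ to $\varpi$. Such a chart is obtained by adjoining the successive quotients $z_1,\ldots,z_{u+u'-1}$ of the merged chain. Each $x_a$ and each $y_b$ is a monomial in the $z_i$. Hence the chart is smooth over the spectrum of
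$$
R[z_1,\ldots,z_{u+u'-1}]/(z_1\cdots z_{u+u'-1}-\varpi).
$$
This proves (i). In (ii), the inverse image of ${\rm pr}_1^*I_a+{\rm pr}_2^*I_b$ is $\pi_1^*I_{\min(a,b)}$, which is invertible. The lift exists by the universal property of the blow-up.
\end{proof}

\end{document}
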